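\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\med}{med}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hmu}{\widehat{\mu}}

\title{How Well Heavy-Tailed Means Can Be Estimated in General Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Euclidean norm, the mean of any distribution with finite covariance can be estimated as accurately as if the data were Gaussian. We show that this fails for general norms, which answers a question left open by the work of Lugosi and Mendelson. In $\ell_q^d$, the optimal estimator loses a factor of order exactly $\sqrt{\min\{q,\log d/\log\log d\}}$ against the Gaussian width. For unconditional norms, the Gaussian rate is attainable with a dimension-free constant, at all confidence levels, if and only if the norms do not contain large copies of $\ell_\infty$. Without unconditionality, no cotype $q>2$ suffices. The worst factor over norms on $\R^d$ lies between $d^{1/6}/\sqrt{\log d}$ and $d^{1/4}$. The main estimator is adversarial. Its generator class is built from subsets of the data, and its discriminator class contains one functional for each pair of generated candidates.
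\end{abstract}

\section{Introduction}

Estimating a mean from heavy-tailed data is a basic problem in statistics \citep{catoni,dllo,lmsurvey}. Let $X_1,\dots,X_n$ be i.i.d.\ from an unknown distribution $\nu$ on $\R^d$, with mean $\mu$ and covariance $\Sigma$. Fix a norm, and let $\F$ be the unit ball of its dual. The error of an estimator,
\[
\|\hmu-\mu\|=\sup_{f\in\F}\ \big\{f(\hmu)-\E_{X\sim\nu}f(X)\big\},
\]
is an adversarial loss with discriminator class $\F$. Estimating the expectations of any finite class of functions, uniformly over the class, is a problem of this form.

Define the Gaussian width and the weak standard deviation by
\[
w(\Sigma):=\E\|G\|,\quad G\sim N(0,\Sigma),\qquad
\sigma(\Sigma):=\sup_{f\in\F}\big(\E f(G)^2\big)^{1/2}.
\]
When $\nu$ is Gaussian, the sample mean satisfies, with probability at least $1-\delta$,
\begin{equation}\label{eq:bench}
\|\hmu-\mu\|\le C\,\frac{w(\Sigma)+\sigma(\Sigma)\sqrt{\log(3/\delta)}}{\sqrt n}.
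\end{equation}
For the Euclidean norm, \citet{lmeuclid} constructed an estimator that satisfies \eqref{eq:bench} for every $\nu$ with finite covariance.

\citet{lmnorm} then asked for the best accuracy in a general norm, with \eqref{eq:bench} as the benchmark. Their estimator attains it with $w(\Sigma)$ replaced by $w(\Sigma)+R_n$, where
\[
R_n:=\E\Big\|n^{-1/2}\sum_{i\le n}\epsilon_i(X_i-\mu)\Big\|
\]
is the Rademacher complexity. The same term appears in \citet{minsker}, \citet{dl} and \citet{or}, and \citet{dl} prove that the Gaussian width is a lower bound. For heavy-tailed $\nu$, the ratio $R_n/w(\Sigma)$ can be almost $\sqrt d$, however large $n$ is. The bound of \citet{depersin} avoids $R_n$ but has $\sigma(\Sigma)\sqrt d$ in place of $w(\Sigma)$. \citet{bm} reach Gaussian-width bounds by generic chaining. They assume access to a metric equivalent to that of $L_2(\nu)$, which for linear functionals amounts to knowing $\Sigma$ up to a constant factor. To our knowledge, two questions have remained open.
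\begin{enumerate}
\item Is \eqref{eq:bench} attainable in every norm when $\nu$ is only known to have finite covariance?
\item If not, in which norms is it attainable, and how much is lost in the others?
\end{enumerate}
We answer the first question in the negative. We answer the second up to universal constants for all $\ell_q$ norms, and with a dichotomy for all unconditional norms.

Our upper bounds rest on the \emph{generator-discriminator-pair regularization} that \citet{liang} introduced for generative adversarial networks. One chooses a generator class just large enough to approximate the target. One then keeps only the discriminators needed to tell its members apart, and concludes by an oracle inequality. This idea suits our problem because $R_n$ is the cost of controlling all of $\F$ at once. If few candidates are generated, few discriminators are needed, and $R_n$ does not appear.

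\subsection{Contributions and Organization}

\paragraph{\it Roadmap of Results}
Let $\kappa_n$ be the smallest factor such that some estimator has error at most $\kappa_n w(\Sigma)/\sqrt n$ with probability $0.9$, for every $\nu$. The benchmark \eqref{eq:bench} would give $\kappa_n\le C$. Table~\ref{tab} lists what we prove.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Norm & Lower bound on $\kappa_n$ & Upper bound on $\kappa_n$ & Result\\
\midrule
$\ell_q^d$ & $\sqrt{q\wedge\frac{\log d}{\log\log d}}$ & $\sqrt{q\wedge\frac{\log d}{\log\log d}}$ & Thm.~\ref{thm:lq}\\[6pt]
unconditional, $\ell_\infty$-index $m$ & $\sqrt{\log m/\log\log m}$ & $\sqrt{\log m}$ & Thm.~\ref{thm:unc}\\[3pt]
worst norm on $\R^d$ & $d^{1/6}/\sqrt{\log d}$ & $d^{1/4}$ & Thm.~\ref{thm:dim}\\[3pt]
worst norm $\Delta$-equivalent to $\ell_2$ & $\Delta$ & $\Delta$ (sample mean) & Thm.~\ref{thm:cotype}\\[3pt]
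worst norm of cotype $q>2$ & unbounded & & Thm.~\ref{thm:cotype}\\
\bottomrule
\end{tabular}
\caption{Roadmap of results. Universal constants are omitted. Each bound holds for all $n$ above a threshold given in the theorem.}\label{tab}
\end{table}

\paragraph{\it Minimax Rates}
The lower bounds hold for all estimators and use only finitely supported distributions. They persist when the dimension is fixed and $n\to\infty$.

\paragraph{\it Pair Regularization}
The first three upper bounds hold at every confidence level $\delta\ge e^{-cn}$, with the same additive term $\sigma(\Sigma)\sqrt{\log(3/\delta)/n}$ as in \eqref{eq:bench}. In particular, \eqref{eq:bench} is attainable in $\ell_q^d$ for every finite $q$, with a constant that does not depend on $d$.

\paragraph{\it Organization}
Section~\ref{sec:minimax} states the minimax results. Section~\ref{sec:est} presents the estimator and its oracle inequality. Section~\ref{sec:disc} discusses what remains open. The main proofs are in Section~\ref{sec:proof}, and the remaining proofs are in Appendix~\ref{sec:app}.

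\subsection{Preliminaries}

The letters $c,C$ denote positive universal constants that may change between lines. We write $[K]=\{1,\dots,K\}$. The variables $\epsilon_i$ are independent random signs, and the $g_i$ are independent standard Gaussians. To cover small arguments, put
\[
\lambda(d):=\frac{\log(16d)}{\log\log(16d)}.
\]
For a positive semidefinite matrix $A$, let $s(A):=(A_{jj}^{1/2})_{j\in[d]}$. We use the following elementary facts without comment. The width $w$ is monotone in the semidefinite order, $w(A+B)\le w(A)+w(B)$, and $\sigma(A)\le\sqrt{\pi/2}\,w(A)$. The largest absolute value among $D$ centered Gaussians of variance at most $v$ has mean at most $\sqrt{2v\log(2D)}$.

\begin{definition}[Price of heavy tails]
For a norm on $\R^d$, $\kappa_n$ is the infimum of all $\kappa$ for which some estimator $\hmu(X_1,\dots,X_n)$, possibly randomized, satisfies
\[
\PP\big(\|\hmu-\mu\|>\kappa\,w(\Sigma)/\sqrt n\big)\le 1/10
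\]
for every $\nu$ with finite covariance.
\end{definition}

A norm is \emph{unconditional} if $|x_j|\le|y_j|$ for all $j$ implies $\|x\|\le\|y\|$. For such a norm, the triangle inequality in $L_2$ and Jensen's inequality give
\begin{equation}\label{eq:s}
\sigma(A)\le\|s(A)\|\le\sqrt{\pi/2}\,w(A).
\end{equation}

\begin{definition}[$\ell_\infty$-index]
The $\ell_\infty$-index of an unconditional norm is the largest $m$ for which there are disjointly supported unit vectors $v_1,\dots,v_m$ with $\|v_1+\dots+v_m\|\le2$.
\end{definition}
For $\ell_q^d$ the index is at most $2^q$.

\section{The Price of Heavy Tails}\label{sec:minimax}

\subsection{Minimax Optimal Rates}

\begin{theorem}[Minimax optimal rates, $\ell_q$]\label{thm:lq}
Consider $\ell_q^d$ with $1\le q\le\infty$, and let $L=q\wedge\lambda(d)$. For all $n\ge CL$,
\[
c\sqrt L\le\kappa_n\le C\sqrt L .
\]
Moreover, for $\delta\in(0,1)$ and $n\ge C(L+\log(3/\delta))$, there is an estimator such that for every $\nu$ with finite covariance, with probability at least $1-\delta$,
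\[
\|\hmu-\mu\|_q\le C\,\frac{\sqrt L\,w(\Sigma)+\sigma(\Sigma)\sqrt{\log(3/\delta)}}{\sqrt n}.
\]
\end{theorem}

\begin{remark}
Taking $q=\infty$ shows that \eqref{eq:bench} is unattainable already for the maximum norm. This does not conflict with the central limit theorem, because the hard distributions depend on $n$.
\end{remark}

\begin{theorem}[Unconditional norms]\label{thm:unc}
For every unconditional norm with $\ell_\infty$-index $m$, and all $n\ge C\log(2m)$,
\[
c\sqrt{\lambda(m)}\le\kappa_n\le C\sqrt{\log(2m)}.
\]
\end{theorem}

Corollary~\ref{cor:unc} gives the upper bound at all confidence levels. Hence a family of unconditional norms admits \eqref{eq:bench} with a common constant if and only if its $\ell_\infty$-indices are bounded. Neither side of Theorem~\ref{thm:unc} can be improved as a function of $m$. By Theorem~\ref{thm:lq}, the left side is attained by $\ell_\infty^m$, and the right side by $\ell_q^d$ with $q=\log_2m$ and $d$ large.

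\begin{remark}[Relations to the literature]
The Rademacher bounds do not yield these results. Let $X=0$ with probability $1-1/n$, and otherwise let $X=\pm\sqrt{nd}\,e_J$ with a uniform sign and index. Then $\Sigma=I$ and $R_n\ge c\sqrt d$ in $\ell_q^d$, while $w(\Sigma)\le C\sqrt q\,d^{1/q}$. The ratio is polynomial in $d$ for each $q>2$. Our lower bounds also show that prior information of the kind used by \citet{bm} cannot be dropped under a second-moment assumption alone.
\end{remark}

\subsection{General Norms}

For unconditional norms the price is at most logarithmic in the dimension. In general it can be polynomial.

\begin{theorem}[Dependence on the dimension]\label{thm:dim}
Let $n\ge C\sqrt d$. Every norm on $\R^d$ has $\kappa_n\le Cd^{1/4}$. Some norm on $\R^d$ has $\kappa_n\ge c\,d^{1/6}/\sqrt{\log(2d)}$.
\end{theorem}

Theorem~\ref{thm:unc} might suggest that copies of $\ell_\infty$ are the only obstruction. The next result shows that they are not.

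\begin{theorem}[Nearly Euclidean and uniformly convex norms]\label{thm:cotype}
Let $k\ge1$ be an integer and $\Delta=2\sqrt k$. There is a dimension $d$ for which the following hold.
\begin{enumerate}
\item Some norm on $\R^d$ with $\|x\|_2\le\|x\|\le\Delta\|x\|_2$ has $\kappa_n\ge\Delta/64$ for all $n\ge k$.
\item For each $2<q<\infty$, some norm on $\R^d$ satisfies Clarkson's inequality
\begin{equation}\label{eq:clark}
\Big\|\frac{x+y}2\Big\|^q+\Big\|\frac{x-y}2\Big\|^q\le\frac{\|x\|^q+\|y\|^q}2
\end{equation}
and has $\kappa_n\ge\Delta^{1-2/q}/64$ for all $n\ge k$.
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
Both parts are optimal in a natural sense. If $\|x\|_2\le\|x\|\le\Delta\|x\|_2$, the sample mean gives $\kappa_n\le C\Delta$. Next, iterating \eqref{eq:clark} gives $\sum_i\|x_i\|^q\le\E\|\sum_i\epsilon_ix_i\|^q$, which is cotype $q$ with constant one. Under cotype $2$, it is classical that $R_n$ is at most a constant multiple of $w(\Sigma)$ \citep{lt}, so \eqref{eq:bench} follows from \citet{lmnorm}. Thus cotype $q$ guarantees the Gaussian rate exactly when $q=2$.
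\end{remark}

\section{A Pair-Regularized Estimator}\label{sec:est}

\subsection{Oracle Inequality and Regularization}

Fix an integer $K\le n/2$. Form $2K$ disjoint blocks of $N=\lfloor n/(2K)\rfloor$ observations, with block means $Y_1,\dots,Y_K$ and $Y_1',\dots,Y_K'$. Each block mean has expectation $\mu$ and covariance
\begin{equation}\label{eq:gamma}
\Gamma=\Sigma/N\preceq(4K/n)\,\Sigma .
\end{equation}
Let $T$ be a measurable rule that maps a finite list of vectors to a vector, and write $Y_J=(Y_b)_{b\in J}$. For $x\in\R^d$, let $f_x$ be the functional of least Euclidean norm in $\F$ with $f_x(x)=\|x\|$. The generator and discriminator classes are
\[
\G:=\{T(Y_J):\emptyset\ne J\subseteq[K]\},\qquad
\F_\G:=\{f_{a-a'}:a,a'\in\G\}.
\]
The second half of the data supplies the regularized plug-in $\widetilde\E f:=\med_b f(Y_b')$. The estimator is
\begin{equation}\label{eq:est}
\hmu\in\argmin_{a\in\G}\ \max_{f\in\F_\G}\ \big|f(a)-\widetilde\E f\big| .
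\end{equation}

\begin{lemma}[Oracle inequality]\label{lem:oracle}
The estimator \eqref{eq:est} satisfies
\[
\|\hmu-\mu\|\le3\min_{a\in\G}\|a-\mu\|+2\max_{f\in\F_\G}\big|\widetilde\E f-f(\mu)\big| .
\]
\end{lemma}

This is the analogue for means of the oracle inequality of \citet{liang}, and its proof goes back to \citet{yatracos}. The loss is the full norm, but the stochastic term involves at most $4^K$ functionals. We generate from all subsets $J$ so that the approximation term needs to be understood only with constant probability.

\begin{definition}
A list $(y_1,\dots,y_K)$ is \emph{$\rho$-safe} if every $I\subseteq[K]$ with $|I|\ge K/2$ contains a nonempty $J$ with $\|T(y_J)-\mu\|\le\rho$.
\end{definition}

\begin{theorem}[Upper rate under pair regularization]\label{thm:pair}
If $(Y_1,\dots,Y_K)$ is $\rho$-safe with probability at least $1/2$, then with probability at least $1-3e^{-K/8}$,
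\[
\|\hmu-\mu\|\le3\rho+88\,\sigma(\Sigma)\sqrt{K/n}.
\]
\end{theorem}

\subsection{Applications: Unconditional Norms and General Norms}

The two corollaries below hold for every $\delta\in(0,1)$ and every $\nu$ with finite covariance. Their estimators depend on the norm and on $\delta$, and use no information about $\nu$.

\begin{corollary}[Trimmed generator]\label{cor:unc}
Consider an unconditional norm with $\ell_\infty$-index $m$. Put $p=\lceil9\log(2m)\rceil$ and $K=\lceil8p+8\log(3/\delta)\rceil$, and assume $n\ge2K$. In each coordinate, let $T$ discard the $p$ largest and the $p$ smallest values and average the rest. On lists of length at most $2p$, let $T$ be the average. Then with probability at least $1-\delta$,
\[
\|\hmu-\mu\|\le C\,\frac{\sqrt{\log(2m)}\,\|s(\Sigma)\|+\sigma(\Sigma)\sqrt{\log(3/\delta)}}{\sqrt n}.
\]
By \eqref{eq:s}, $\|s(\Sigma)\|$ may be replaced by $w(\Sigma)$.
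\end{corollary}

\begin{corollary}[Averaging generator]\label{cor:dim}
Consider any norm on $\R^d$. Put $K=\lceil\sqrt d+8\log(3/\delta)\rceil$, assume $n\ge2K$, and let $T$ be the average. Then with probability at least $1-\delta$,
\[
\|\hmu-\mu\|\le C\,\frac{d^{1/4}\,w(\Sigma)+\sigma(\Sigma)\sqrt{\log(3/\delta)}}{\sqrt n}.
\]
\end{corollary}

Taking $\delta=1/10$ gives the upper bounds in Theorems~\ref{thm:unc} and~\ref{thm:dim}.

\section{Discussions and Future Work}\label{sec:disc}

\subsection{The Role of the Covariance}

In the hard instances for Theorem~\ref{thm:lq}, only about $k$ observations are nonzero. A typical coordinate has small variance, so it adds little to the Gaussian width. But there are so many coordinates that several of them are equal to one on all $k$ observations by chance. The data cannot tell these apart from a coordinate that is always equal to one. An estimator that knew the variance of each coordinate could do so. Knowing $w(\Sigma)$ up to a constant does not help.

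\subsection{Open Questions}

We have not determined the exponent of $d$ in Theorem~\ref{thm:dim}, which lies in $[1/6,1/4]$. We also do not have a geometric description of all norms with bounded price. Theorem~\ref{thm:cotype} shows that cotype alone cannot provide one. Finally, \eqref{eq:est} examines $e^{O(K)}$ candidates and functionals. For fixed $m$ in Corollary~\ref{cor:unc} this is polynomial in $1/\delta$, and we do not know whether time polynomial in $\log(1/\delta)$ is possible.

\section{Proof of Main Results}\label{sec:proof}

\subsection{Oracle Inequalities}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $D(a)$ be the objective in \eqref{eq:est}, and let $a_\star\in\G$ be closest to $\mu$. The functional $f=f_{\hmu-a_\star}$ belongs to $\F_\G$. Hence
\[
\|\hmu-a_\star\|=f(\hmu)-f(a_\star)\le D(\hmu)+D(a_\star)\le2D(a_\star).
\]
Also $D(a_\star)\le\|a_\star-\mu\|+\max_{f\in\F_\G}|\widetilde\E f-f(\mu)|$. The triangle inequality finishes the proof.
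\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
We bound the two terms of Lemma~\ref{lem:oracle}.

\paragraph{\it Step 1: approximation term}
Apply Lemma~\ref{lem:facts}(a) with $t=K/2$. With probability at least $1-2e^{-K/8}$, the list $Y$ agrees with some $\rho$-safe list $y$ on a set $I$ with $|I|\ge K/2$. For the subset $J\subseteq I$ given by safety, $T(y_J)=T(Y_J)$ lies in $\G$ and is within $\rho$ of $\mu$.

\paragraph{\it Step 2: stochastic term}
Condition on $Y$, which fixes $\F_\G$. If $|\widetilde\E f-f(\mu)|>22\sigma(\Gamma)$, then at least $K/2$ blocks have $|f(Y_b'-\mu)|>22\sigma(\Gamma)$. By Chebyshev's inequality, this has probability at most $2^K22^{-K}$. A union bound over $4^K$ functionals gives $(8/22)^K\le e^{-K}$. Finally, $\sigma(\Gamma)\le2\sigma(\Sigma)\sqrt{K/n}$ by \eqref{eq:gamma}.
\end{proof}

\subsection{Minimax Lower Bounds}

All lower bounds use the following reduction. Placing most of the mass at zero is a familiar device in one dimension \citep{dllo}.

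\begin{lemma}[Thinning]\label{lem:thin}
Let $\{\pi_\theta\}$ be a finite family of distributions on $\R^d$, with means $a_\theta$ and second-moment matrices $M_\theta$ satisfying $w(M_\theta)\le W$. Suppose that, under some prior on $\theta$, every randomized estimator based on $4k$ draws from $\pi_\theta$ has $\PP(\|\widehat a-a_\theta\|\ge\varepsilon)\ge1/3$. Then $\kappa_n\ge\varepsilon\sqrt k/W$ for all $n\ge k$.
\end{lemma}

\begin{proof}
Let $\alpha=k/n$ and $X_i=\xi_iU_i$, where $\xi_i\sim\mathrm{Bernoulli}(\alpha)$ and $U_i\sim\pi_\theta$ are independent. Then $\mu=\alpha a_\theta$ and $\Sigma\preceq\alpha M_\theta$, so $w(\Sigma)/\sqrt n\le\alpha W/\sqrt k$.

By Markov's inequality, $\sum_i\xi_i\le4k$ with probability at least $3/4$. Given any such $\xi$, the vector $\hmu/\alpha$ is an estimator of $a_\theta$ from at most $4k$ draws. So for some $\theta$ we have $\PP(\|\hmu-\mu\|\ge\alpha\varepsilon)\ge1/4$. Since $\alpha\varepsilon\ge(\varepsilon\sqrt k/W)\,w(\Sigma)/\sqrt n$, the claim follows.
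\end{proof}

The estimation hypothesis of Lemma~\ref{lem:thin} holds for a family $\pi_0,\pi_1,\dots,\pi_D$ whenever
\begin{equation}\label{eq:lecam}
\min_{j\ge1}\|a_j-a_0\|\ge2\varepsilon
\qquad\text{and}\qquad
d_{TV}\Big(\pi_0^{\otimes4k},\ \frac1D\sum_{j=1}^D\pi_j^{\otimes4k}\Big)\le\frac14 .
\end{equation}
To see this, give $\pi_0$ prior mass $1/2$ and spread the rest evenly. The test that accepts $\pi_0$ when $\|\widehat a-a_0\|<\varepsilon$ errs with probability at least $3/8$. Whenever it errs, $\|\widehat a-a_\theta\|\ge\varepsilon$.

We also note that $\kappa_n\ge1/2$ for every norm and every $n$. For a unit vector $v$, the laws $N(0,vv^\top)$ and $N(v/\sqrt n,vv^\top)$ have width at most one. By Pinsker's inequality their $n$-fold products are within $1/2$ in total variation. So under one of them the error is at least $1/(2\sqrt n)$ with probability at least $1/4$. This covers all cases below in which the claimed lower bound is at most a constant.

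\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:lq} and~\ref{thm:unc}]
The proof has two steps.

\paragraph{\it Step 1: a hidden coordinate}
Let $v_1,\dots,v_D$ be unit vectors, and let $\gamma\ge1$ satisfy $\E\|\sum_lg_lv_l\|\le\gamma$. We claim that
\begin{equation}\label{eq:cond}
D\ge4(2\gamma^2)^{4k}\quad\Longrightarrow\quad\kappa_n\ge\sqrt k/4\ \text{ for all }n\ge k.
\end{equation}
Put $u=1/(2\gamma^2)$. Let $Z_1,\dots,Z_D$ be independent, equal to $1$ and to $-1$ with probability $u$ each, and zero otherwise. Let $\pi_0$ be the law of $\sum_lZ_lv_l$. Let $\pi_j$ be the law of the same sum with $Z_j$ replaced by $1$.

Then $a_0=0$ and $a_j=v_j$. Also $M_0=2u\sum_lv_lv_l^\top$ and $M_j\preceq v_jv_j^\top+M_0$. So all widths are at most $1+\sqrt{2u}\,\gamma=2$.

Suppose that we observe $4k$ copies $Z^{(i)}$ of the coefficient vector itself, which can only increase the total variation distance. The likelihood ratio of the mixture to the null is
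\[
\frac1D\sum_{j=1}^Du^{-4k}\,\one\{Z_j^{(i)}=1\text{ for all }i\}.
\]
Under the null, its variance is at most $u^{-4k}/D\le1/4$. The total variation distance is at most half the standard deviation. Thus \eqref{eq:lecam} holds with $\varepsilon=1/2$, and Lemma~\ref{lem:thin} gives \eqref{eq:cond}.

\paragraph{\it Step 2: choice of vectors}
In $\ell_q^d$, take the standard basis, with $D=d$ and $\gamma=d^{1/q}\sqrt{2\log(2d)}$. Let $k=\lfloor c_0L\rfloor$ for a small universal $c_0$. We may assume $k\ge1$. Then
\[
(2\gamma^2)^{4k}\le d^{8k/q}(\log16d)^{12k}\le(16d)^{20c_0}.
\]
Since $k\ge1$ forces $\lambda(d)\ge1/c_0$, the right side is at most $d/4$ when $c_0$ is small.

For an unconditional norm, take the $m$ vectors in the definition of the index. They satisfy $\|\sum_lg_lv_l\|\le2\max_l|g_l|$, so we may take $\gamma=2\sqrt{2\log(2m)}$. With $k=\lfloor c_0\lambda(m)\rfloor\ge1$, we get $(2\gamma^2)^{4k}\le(\log16m)^{16k}\le(16m)^{16c_0}\le m/4$.
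\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:dim}]
We may assume that $d=b^3$ with $b$ a large integer. For other $d$, extend the norm on $\R^{b^3}$, $b=\lfloor d^{1/3}\rfloor$, by adding unused coordinates. Identify the coordinates with $[b^2]\times[b]$. Put
\[
D=\lceil e^b\rceil,\qquad k=\lfloor b/(8\log b)\rfloor,\qquad h=4k .
\]

\paragraph{\it Step 1: a random family of sets}
Let $S_1,\dots,S_D$ be the graphs of independent uniformly random functions $[b^2]\to[b]$. Let $\pi_0$ be the law of the basis vector $e_y$ with $y$ uniform over all coordinates. Let $\pi_j$ be its law with $y$ uniform on $S_j$.

For $j\ne l$, the size $|S_j\cap S_l|$ is binomial with mean $b$. It exceeds $6b$ with probability at most $e^{(e-1)b-6b}\le e^{-4b}$. So with probability tending to one as $b\to\infty$,
\begin{equation}\label{eq:overlap}
|S_j\cap S_l|\le6b\qquad\text{for all }j\ne l.
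\end{equation}

The likelihood ratio of the mixture to $\pi_0^{\otimes h}$ is $\Lambda=D^{-1}\sum_jb^h\one\{y_1,\dots,y_h\in S_j\}$. The total variation distance equals the mean of $(1-\Lambda)_+$ under the null. Fix $y_1,\dots,y_h$ with distinct first components. Over the choice of the sets, $\Lambda$ then has mean one and variance at most $b^h/D\le e^{-b/2}$. So the expected total variation distance is at most $h^2/(2b^2)+e^{-b/4}$, which tends to zero. We can therefore fix sets that satisfy both \eqref{eq:overlap} and the second condition in \eqref{eq:lecam}.

\paragraph{\it Step 2: the norm}
Let $f_j(x)=\sum_{y\in S_j}x_y$, and define $\|x\|=\|x\|_2\vee\max_j|f_j(x)|$. Then $\|a_j-a_0\|\ge f_j(a_j-a_0)=1-1/b\ge1/2$.

Each $M_j$ is diagonal with trace one. Under $N(0,M_0)$, every $f_l$ has variance $1/b$. Under $N(0,M_j)$ with $j\ge1$, the functional $f_j$ has variance one, and every other $f_l$ has variance at most $6/b$ by \eqref{eq:overlap}. Since $\log(2D)\le2b$, all widths are at most $1+1+\sqrt{24}\le7$. Lemma~\ref{lem:thin} with $\varepsilon=1/4$ gives $\kappa_n\ge\sqrt k/28$.
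\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cotype}]
We build a family with one bit for each possible sample, in such a way that the sample carries no information about its own bit.

\paragraph{\it Step 1: construction}
Let $h=4k$ and $r=h^3$, so that $\Delta=\sqrt h$. The parameters are all functions $\theta:[r]^h\to\{0,1\}$. Let $\omega\subseteq[r]$ contain each point independently with probability $1/h$, and denote its law by $P$. Write $\theta_\omega$ for the restriction of $\theta$ to $([r]\setminus\omega)^h$. Index the coordinates of $\R^d$ by all pairs $(\omega,\theta_\omega)$. For $y\in[r]$, define the Euclidean unit vectors
\[
\psi_\theta=\sum_\omega\sqrt{P(\omega)}\,e_{(\omega,\theta_\omega)},\qquad
x_{\theta,y}=\sqrt h\sum_{\omega\ni y}\sqrt{P(\omega)}\,e_{(\omega,\theta_\omega)} .
\]
Let $\pi_\theta$ be the law of $x_{\theta,y}$ with $y$ uniform on $[r]$. For each parameter $\eta$, put $f_\eta(x)=\sqrt h\,\langle\psi_\eta,x\rangle$. The norm $\|x\|=\|x\|_2\vee\max_\eta|f_\eta(x)|$ lies between $\|x\|_2$ and $\Delta\|x\|_2$.

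\paragraph{\it Step 2: width}
Fix $\theta$ and $\eta$. Let $H=\{\omega:\theta_\omega=\eta_\omega\}$. This is the family of sets that meet every tuple on which $\theta$ and $\eta$ differ, so it is closed under taking supersets. Therefore
\begin{equation}\label{eq:pivot}
f_\eta(x_{\theta,y})=P(H\mid y\in\omega)=P(H)+u(y),\qquad
u(y):=P\big(\omega\notin H,\ \omega\cup\{y\}\in H\big).
\end{equation}
If $\omega\notin H$, then $\omega$ misses one of those tuples. Any $y$ with $\omega\cup\{y\}\in H$ must be among the $h$ entries of that tuple. Hence $\sum_yu(y)\le h$.

The vector $G=r^{-1/2}\sum_yg_yx_{\theta,y}$ has law $N(0,M_\theta)$. By \eqref{eq:pivot}, simultaneously for all $\eta$,
\[
|f_\eta(G)|\le r^{-1/2}\Big|\sum_yg_y\Big|+hr^{-1/2}\max_y|g_y| .
\]
Since $h\ge4$ and $\E\|G\|_2\le1$, we obtain $w(M_\theta)\le2+\sqrt{2\log(2h^3)/h}\le4$.

\paragraph{\it Step 3: an invisible bit}
Let $\theta$ be uniform, and let $\mathbf y=(y_1,\dots,y_h)$ be the indices of the $h$ draws. Obtain $\theta'$ from $\theta$ by flipping its value at $\mathbf y$. If $y_i\in\omega$, then $\theta_\omega=\theta'_\omega$. So $x_{\theta,y_i}=x_{\theta',y_i}$ for all $i$. On the other hand, $f_\theta(a_\theta)=1$, and \eqref{eq:pivot} gives
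\begin{equation}\label{eq:sep}
f_\theta(a_\theta-a_{\theta'})\ge(1-1/h)^h-h/r\ge(3/4)^4-1/16\ge1/4 .
\end{equation}
Condition on $\mathbf y$ and on all other values of $\theta$. The data are then fixed, and two means at distance at least $1/4$ are equally likely. So every estimator has error at least $1/8$ with probability at least $1/2$. Lemma~\ref{lem:thin} gives $\kappa_n\ge\sqrt k/32=\Delta/64$, which proves the first part.

\paragraph{\it Step 4: interpolation}
Let $E_0$ be $\mathbb C^d$ with the norm given by the same formula, and let $E_1$ be $\mathbb C^d$ with the Euclidean norm. Put $t=2/q$. Let $\|\cdot\|_{[t]}$ be the norm of the complex interpolation space $[E_0,E_1]_t$, restricted to $\R^d$. We apply Lemma~\ref{lem:facts}(e) three times.

First, the map $(x,y)\mapsto(\frac{x+y}2,\frac{x-y}2)$ has norm at most $1$ on $\ell_\infty^2(E_0)$ and norm $2^{-1/2}$ on $\ell_2^2(E_1)$. Its norm on $\ell_q^2([E_0,E_1]_t)$ is therefore at most $2^{-1/q}$. This is the classical interpolation proof of \eqref{eq:clark}. Second, $\|x\|_{[t]}\le\|x\|^{1-t}\|x\|_2^t\le\|x\|$, so the widths remain at most $4$. Third, $f_\theta$ has norm at most $1$ on $E_0$ and at most $\Delta$ on $E_1$. So \eqref{eq:sep} gives $\|a_\theta-a_{\theta'}\|_{[t]}\ge\Delta^{-t}/4$. Step 3 now yields $\kappa_n\ge\Delta^{1-t}/64$.
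\end{proof}

\subsection{Rates for the Pair-Regularized Estimator}

Write $Z_b=Y_b-\mu$. Both rules $T$ commute with translations, so $T(Y_J)-\mu=T(Z_J)$.

\begin{proof}[Proof of Corollary~\ref{cor:unc}]
Let $s=s(\Gamma)$ and $\tau=\sqrt{K/p}\,s$. Coordinates with $s_j=0$ vanish almost surely and can be ignored. Let $V_b$ be $Z_b$ with its $j$-th coordinate clipped to $[-\tau_j,\tau_j]$. The clipping is used only in the analysis.

\paragraph{\it Step 1: trimming versus clipping}
Let $Z^*_{1j}\ge\dots\ge Z^*_{Kj}$ be the values $|Z_{bj}|$, $b\in[K]$, in decreasing order. Put $Q_j=\sum_{i>p}(Z^*_{ij}-\tau_j)_+$.

Fix $I$ with $|I|\ge K/2$, and let $I_j\subseteq I$ be the indices that $T$ retains in coordinate $j$. The $l$-th largest positive retained value is at most $Z^*_{p+l,j}$, because $p$ values at least as large were discarded. The same bound holds for the magnitudes of the negative retained values. Hence
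\[
\Big|\sum_{b\in I_j}Z_{bj}-\sum_{b\in I}V_{bj}\Big|
\le\sum_{b\in I_j}(|Z_{bj}|-\tau_j)_++2p\tau_j\le2Q_j+2p\tau_j .
\]
Since $|I_j|=|I|-2p\ge K/4$, unconditionality gives
\begin{equation}\label{eq:trim}
\frac K4\max_{|I|\ge K/2}\|T(Z_I)\|\le\max_I\Big\|\sum_{b\in I}V_b\Big\|+2\|Q\|+2\sqrt{pK}\,\|s\| .
\end{equation}

\paragraph{\it Step 2: the excess}
For $x\ge1$, Chebyshev's inequality gives
\[
\PP(Z^*_{ij}>x\tau_j)\le\binom Ki\Big(\frac p{Kx^2}\Big)^i\le\Big(\frac{ep}i\Big)^ix^{-2i}.
\]
For $i>p$, it follows that
\[
\E(Z^*_{ij}-\tau_j)_+^p\le\tau_j^p\Big(\frac{ep}i\Big)^i\int_1^\infty px^{p-1-2i}\,dx\le\tau_j^p\Big(\frac{ep}i\Big)^i .
\]
The function $(e/x)^x$ decreases on $[1,\infty)$. By Minkowski's inequality,
\[
(\E Q_j^p)^{1/p}\le\tau_j\sum_{i>p}\Big(\frac{ep}i\Big)^{i/p}\le p\tau_j\int_1^\infty(e/x)^x\,dx\le C\sqrt{pK}\,s_j .
\]
Lemma~\ref{lem:lattice} then gives $\E\|Q\|\le C\sqrt{pK}\,\|s\|$.

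\paragraph{\it Step 3: the clipped sums}
By Lemma~\ref{lem:facts}(b), the $L_p$ norm of $\sum_b\epsilon_bV_{bj}$ is at most $C(\sqrt{pK}\,s_j+p\tau_j)=2C\sqrt{pK}\,s_j$. So Lemma~\ref{lem:lattice} gives $\E\|\sum_b\epsilon_bV_b\|\le C\sqrt{pK}\,\|s\|$.

Next, $\E|Z_{1j}-V_{1j}|\le s_j^2/\tau_j=\sqrt{p/K}\,s_j$. For $f\in\F$, unconditionality gives $\sum_j|f(e_j)|s_j\le\|s\|$. Hence $\E|f(V_1)|\le\sigma(\Gamma)+\sqrt{p/K}\,\|s\|$. By Lemma~\ref{lem:subsums},
\[
\E\max_I\Big\|\sum_{b\in I}V_b\Big\|\le K\sigma(\Gamma)+C\sqrt{pK}\,\|s\| .
\]

\paragraph{\it Step 4: conclusion}
Take expectations in \eqref{eq:trim} and use Markov's inequality. With probability at least $1/2$, the list $Y$ is $\rho$-safe for
\[
\rho=C\big(\sigma(\Gamma)+\sqrt{p/K}\,\|s\|\big)\le C\,\frac{\sqrt K\,\sigma(\Sigma)+\sqrt p\,\|s(\Sigma)\|}{\sqrt n}.
\]
Apply Theorem~\ref{thm:pair}, insert the value of $K$, and use $\sigma(\Sigma)\le\|s(\Sigma)\|$.
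\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Restricting to the range of $\Gamma$, we may assume that $\Gamma$ is invertible. Let $U_b=\Gamma^{-1/2}Z_b$, and call $b$ \emph{good} if $\|U_b\|_2^2\le16d$. Each index fails to be good with probability at most $1/16$. So with probability at least $3/4$, at most $K/4$ indices fail.

Put $V_b=Z_b\one\{b\text{ good}\}$, and let $\Lambda$ be the largest eigenvalue of $\sum_{b\text{ good}}U_bU_b^\top$. Lemma~\ref{lem:facts}(c) with $t=\frac12\log(ed)$ gives
\[
\E\Lambda\le2\sqrt{ed}\,K+32d\le36K\sqrt d,
\]
where we used $K\ge\sqrt d$. Given the data, $\sum_bg_bV_b$ is Gaussian with covariance at most $\Lambda\Gamma$. Therefore
\[
\E\Big\|\sum_b\epsilon_bV_b\Big\|\le\sqrt{\pi/2}\ \E\Big\|\sum_bg_bV_b\Big\|\le C\sqrt K\,d^{1/4}w(\Gamma).
\]
Also $\E|f(V_1)|\le\sigma(\Gamma)$ for $f\in\F$. By Lemma~\ref{lem:subsums} and Markov's inequality, with probability at least $3/4$,
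\[
\max_J\Big\|\sum_{b\in J}V_b\Big\|\le C\big(K\sigma(\Gamma)+\sqrt K\,d^{1/4}w(\Gamma)\big).
\]
Suppose that both events occur. Given $I$ with $|I|\ge K/2$, let $J$ be its set of good indices, so that $|J|\ge K/4$. This shows that $Y$ is $\rho$-safe for $\rho=C(\sigma(\Gamma)+d^{1/4}w(\Gamma)/\sqrt K)$. Theorem~\ref{thm:pair} and \eqref{eq:gamma} bound the error by $C(\sqrt K\sigma(\Sigma)+d^{1/4}w(\Sigma))/\sqrt n$. Insert the value of $K$ and use $\sigma(\Sigma)\le Cw(\Sigma)$.
\end{proof}

\appendix

\section{Remaining Proofs}\label{sec:app}

\subsection{The Sharp Upper Bound for $\ell_q$}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:lq}]
Write $w=w(\Sigma)$ and $\sigma=\sigma(\Sigma)$. For finite $q$,
\[
(\E\|G\|_q^q)^{1/q}=(\E|g_1|^q)^{1/q}\,\|s(\Sigma)\|_q\ge c\sqrt q\,\|s(\Sigma)\|_q .
\]
By Lemma~\ref{lem:facts}(d), the left side is at most $w+C\sqrt q\,\sigma$. Hence
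\begin{equation}\label{eq:sq}
\|s(\Sigma)\|_q\le C\big(\sigma+w/\sqrt q\big).
\end{equation}
This also holds for $q=\infty$, where $\|s(\Sigma)\|_\infty=\sigma$. Put $K=\lceil12\lambda(d)+\log(3/\delta)\rceil$.

\paragraph{\it Case 1: $q\le K$}
Here $q\le C(L+\log(3/\delta))$. Since $m\le2^q$, Corollary~\ref{cor:unc} and \eqref{eq:sq} bound the error by $C(w+\sigma\sqrt q+\sigma\sqrt{\log(3/\delta)})/\sqrt n$. The claim follows from $\sigma\le Cw$.

\paragraph{\it Case 2: $q>K$}
Here $L=\lambda(d)$. Let $\hmu$ be the coordinatewise median of the block means $Y_1,\dots,Y_K$, and let $s=s(\Gamma)$. By Sudakov's inequality, Lemma~\ref{lem:facts}(d), there is a map $\phi:[d]\to[d]$ with at most $e^K$ values such that, for all $j$,
\[
\big(\E(Z_{1j}-Z_{1\phi(j)})^2\big)^{1/2}\le\eta:=Cw(\Gamma)/\sqrt K .
\]

Consider $K$ independent copies of a centered variable with standard deviation at most $v$. The probability that at least $K/4$ of them exceed $xv$ in absolute value is at most $2^Kx^{-K/2}$. Apply this with $x=4e^4$ to each coordinate in the range of $\phi$. Apply it with $x=4e^2d^{2/K}$ to each of the $d$ differences $Z_{bj}-Z_{b\phi(j)}$. With probability at least $1-2e^{-K}\ge1-\delta$, for every $j$, more than half of the blocks satisfy both bounds. Since $s_{\phi(j)}\le s_j+\eta$, we get
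\[
|\hmu_j-\mu_j|\le C\big(s_j+d^{2/K}\eta\big)\qquad\text{for all }j .
\]
Now $d^{1/q}\le d^{1/K}$ and $d^{3/K}\le(\log16d)^{1/4}\le\sqrt{\lambda(d)}$. By \eqref{eq:gamma} and \eqref{eq:sq},
\[
\|\hmu-\mu\|_q\le C\big(\|s\|_q+d^{3/K}\eta\big)\le C\,\frac{\sqrt K\,\sigma+w+\sqrt{\lambda(d)}\,w}{\sqrt n}.
\]
Inserting the value of $K$ completes the proof.
\end{proof}

\subsection{Supporting Lemmas}

The first lemma is a quantitative form of Maurey's theorem that a lattice without large copies of $\ell_\infty$ is $p$-concave for some finite $p$; see \citet[Section 1.f]{ltz}. We give a direct proof with the dependence on $m$ that we need.

\begin{lemma}\label{lem:lattice}
Consider an unconditional norm with $\ell_\infty$-index $m$, and let $p\ge9\log(2m)$. If a random vector $Z$ satisfies $(\E|Z_j|^p)^{1/p}\le x_j$ for all $j$, then $\E\|Z\|\le C\|x\|$.
\end{lemma}

\begin{proof}
Put $B=2m$, and write $x_A$ for the restriction of $x$ to the coordinates in $A$.

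Among disjoint pieces of any nonzero vector, at most $m$ have at least half of its norm. Otherwise, $m+1$ normalized pieces would have a sum of norm at most $2$. So the average norm of $B$ disjoint pieces is at most $3/4$ of the whole. Grouping the pieces and iterating, the average norm of $B^l$ disjoint pieces of $x$ is at most $(3/4)^l\|x\|$.

For $l\ge1$, let $\beta_l$ be the supremum of $\E\|x_A\|$ over random sets $A$ with $\PP(j\in A)\le B^{-l}$ for all $j$. Take $B^{l-1}$ independent copies $A_i$ of such a set, and put $A_i'=A_i\setminus\bigcup_{i'\ne i}A_{i'}$. The sets $A_i'$ are disjoint, and $\PP(j\in A_i\setminus A_i')\le B^{l-1}B^{-2l}=B^{-l-1}$. Averaging over $i$ gives
\[
\beta_l\le(3/4)^{l-1}\|x\|+\beta_{l+1}.
\]
Since $\beta_l\le dB^{-l}\|x\|\to0$, it follows that $\beta_l\le4(3/4)^{l-1}\|x\|$.

Finally, let $A^{(l)}=\{j:|Z_j|>(9/8)^lx_j\}$. As $(9/8)^p\ge B$, Markov's inequality gives $\PP(j\in A^{(l)})\le B^{-l}$. Coordinatewise, $|Z|\le\frac98x+\sum_{l\ge1}(9/8)^{l+1}x_{A^{(l)}}$ almost surely. Take norms and expectations. The resulting series converges because $\frac98\cdot\frac34<1$.
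\end{proof}

The next lemma bounds all subset sums at once. It is a form of the resilience property of \citet{scv}.

\begin{lemma}\label{lem:subsums}
For i.i.d.\ integrable random vectors $V_1,\dots,V_K$ and any norm,
\[
\E\max_{I\subseteq[K]}\Big\|\sum_{b\in I}V_b\Big\|\le K\sup_{f\in\F}\E|f(V_1)|+2\,\E\Big\|\sum_b\epsilon_bV_b\Big\| .
\]
\end{lemma}

\begin{proof}
The maximum is at most $\sup_f\sum_b|f(V_b)|$. By centering and symmetrization, its expectation is at most $K\sup_f\E|f(V_1)|+2\E\sup_f\sum_b\epsilon_b|f(V_b)|$. The contraction principle \citep[Chapter 4]{lt} removes the last absolute values.
\end{proof}

\begin{lemma}[Standard results]\label{lem:facts}
\leavevmode
\begin{enumerate}
\item[(a)] \citep{mcd} Let $Y$ have $K$ independent components, and let $d_H$ be the Hamming distance. For measurable $A$ and $t\ge0$,
\[
\PP(Y\in A)\,\PP(d_H(Y,A)\ge t)\le e^{-t^2/(2K)}.
\]
\item[(b)] (Bernstein's inequality; \citealp{blm}) Let $S$ be a sum of independent centered variables, each bounded by $\tau$, with $\E S^2\le v$. Then $(\E|S|^p)^{1/p}\le C(\sqrt{pv}+p\tau)$ for $p\ge1$.
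\item[(c)] \citep[Theorem 5.1.1]{tropp} Let $A_b$ be independent $d\times d$ random matrices with $0\preceq A_b\preceq RI$ and $\sum_b\E A_b\preceq KI$. For every $t>0$, the largest eigenvalue of $\sum_bA_b$ has mean at most $(e^t-1)K/t+R\log(d)/t$.
\item[(d)] (Gaussian concentration and Sudakov's inequality; \citealp[Chapter 3]{lt}) Let $G\sim N(0,A)$. For any norm and $q\ge1$, $(\E\|G\|^q)^{1/q}\le w(A)+C\sqrt q\,\sigma(A)$. Let $\mathcal N(\eta)$ be the covering number of $[d]$ in the pseudometric $(\E(G_i-G_j)^2)^{1/2}$. Then $\eta\sqrt{\log\mathcal N(\eta)}\le C\,\E\max_jG_j$.
\item[(e)] (Complex interpolation; \citealp[Chapters 4 and 5]{bl}) Let $E_0,E_1$ be $\mathbb C^d$ with two norms, and let $E_t=[E_0,E_1]_t$ with $0<t<1$. Then $\|x\|_{E_t}\le\|x\|_{E_0}^{1-t}\|x\|_{E_1}^t$. A linear map between two such couples, with endpoint norms $N_0$ and $N_1$, has norm at most $N_0^{1-t}N_1^t$ between the interpolation spaces. Moreover, $[\ell_\infty^2(E_0),\ell_2^2(E_1)]_t=\ell_{2/t}^2(E_t)$ isometrically.
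\end{enumerate}
\end{lemma}

\end{document}
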